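\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\square$\par\vspace{.2cm}}

\title{Exact asymptotics of the density of states \\ across a topological phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The integrated density of states of a disordered generalized Su-Schrieffer-Heeger chain is determined near zero energy. Away from the topological phase boundary it is asymptotic to an explicit constant times $E^\nu$, with a log-periodic amplitude for arithmetic disorder. On the boundary, the Dyson spike and the Lyapunov exponent are expanded through order $|\log E|^{-3}$. Neither result requires smoothness of the disorder. Under Cram\'er's condition, one closed formula gives both quantities up to a power of $E$, uniformly across the transition. As a corollary, the Derrida-Hilhorst conjecture for the Ising chain in a bounded random field holds for all exponents. The proofs use martingales built from the affine dynamics near the two fixed points of the transfer matrices.
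\end{abstract}

\section{Context and main results}

The Su-Schrieffer-Heeger (SSH) chain \cite{SSH} is the simplest chiral topological insulator. When its couplings are random, its winding number jumps at those parameters at which the Lyapunov exponent at energy zero vanishes \cite{MSHP}. De Moor, Sadel and Schulz-Baldes \cite{DSS1} showed that this phase boundary is visible in the integrated density of states (IDOS). They found the exponent of a pseudo-gap away from the boundary and the leading term of a Dyson spike on it. This paper computes the amplitude of the pseudo-gap and the corrections to the spike, and shows how one regime turns into the other.

\vspace{.2cm}

The model is that of \cite{DSS1}. Let $(t_n,M_n)_{n\in\mathbb{Z}}$ be i.i.d.\ copies of a pair $(t,M)\in\mathbb{C}\times\mathbb{C}^{L\times L}$ (the phases of the $t_n$ play no role). On $\ell^2(\mathbb{Z},\mathbb{C}^{2L})$ consider
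$$
(H\psi)_n=-t_{n+1}\begin{pmatrix}0&e_1e_L^*\\0&0\end{pmatrix}\psi_{n+1}+\begin{pmatrix}0&M_n\\M_n^*&0\end{pmatrix}\psi_n-\overline{t_n}\begin{pmatrix}0&0\\e_Le_1^*&0\end{pmatrix}\psi_{n-1}\,.
$$
Let $H_N$ be the restriction to the cells $1,\dots,N$. The IDOS $\Nn(E)$ is the almost sure limit of the fraction of eigenvalues of $H_N$ in $(-\infty,E]$, and $\gamma(E)$ is the Lyapunov exponent of the $2\times2$ transfer matrices recalled in Section~\ref{sec:transfer}. One has $\Nn(0)=\frac12$, and by symmetry only $E>0$ needs to be considered. Set
$$
\kappa=|t\,e_L^*M^{-1}e_1|^{-1}\,,\qquad \sigma^2=\mathrm{Var}(\log\kappa)\,.
$$
(In \cite{DSS1} the vectors $e_1,e_L$ appear in the opposite order; the present order is the one produced by \eqref{eq:rec} below.) As in \cite{DSS1}, the disorder is bounded.

\vspace{.2cm}

\noindent{\bf Hypothesis:} {\it There is a constant $K$ such that $\sigma^2\geq1/K$ and almost surely $|t|^{\pm1}$, $\|M^{\pm1}\|$ and $\kappa$ are at most $K$. The variable $\log\kappa$ takes both signs with positive probability.}

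\vspace{.2cm}

One has $\gamma(0)=|\EE\log\kappa|$, and the phase boundary is given by $\EE\log\kappa=0$. Off the boundary, let $\nu>0$ be the modulus of the nonzero real root of $\EE\kappa^s=1$. On the boundary put $\nu=0$. The law is called \emph{arithmetic} if $\log\kappa$ takes its values in a discrete subgroup of $\mathbb{R}$, and the positive generator of the smallest such group is its \emph{span}. \emph{Cram\'er's condition} is $\limsup_{s\to\infty}|\EE\kappa^{is}|<1$. It holds, for example, if the law of $\kappa$ has an absolutely continuous component. We also need the triples
\begin{equation}\label{eq:triple}
(A,p,q)=\big(\kappa^{-2},\,\|M^{-1}e_1\|^2,\,|t|^2\|(M^*)^{-1}e_L\|^2\big)\,,\qquad (A^\vee,p^\vee,q^\vee)=\big(\tfrac1A,\tfrac qA,\tfrac pA\big)\,.
\end{equation}
If $\EE\log\kappa>0$, let $U=\sum_{k\geq1}p_kA_1\cdots A_{k-1}$ and $V=\sum_{k\geq1}q_kA_1\cdots A_{k-1}$, and with $(A,p,q)$ independent of these put
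\begin{equation}\label{eq:Qbar}
\begin{gathered}
J_U(s)=\EE\big[(AU+p)^s-(AU)^s\big]\,,\qquad J_V(s)=\EE\big[(AV+q)^s-(AV)^s\big]\,,\\
\overline Q=\frac{J_U(\nu/2)\,J_V(\nu/2)}{L\,\nu\,\EE(A^{\nu/2}\log A)}\,.
\end{gathered}
\end{equation}
If $\EE\log\kappa<0$, use the second triple of \eqref{eq:triple} in these definitions.

\begin{theorem}\label{theo:gap}
Let $\EE\log\kappa\neq0$. Then, as $E\downarrow0$,
$$
\Nn(E)-\tfrac12\;=\;E^\nu\,\big(Q(\log E)+o(1)\big)\,.
$$
For non-arithmetic laws, $Q$ is the constant $\overline Q\in(0,\infty)$. For arithmetic laws, $Q$ is continuous, strictly positive, periodic with the span as a period, and has mean $\overline Q$. In the arithmetic case and under Cram\'er's condition, the term $o(1)$ is $\Oo(E^\delta)$ for some $\delta>0$.
\end{theorem}

An example in Section~\ref{sec:unbalanced} shows that $Q$ need not be constant. The next two results are stated for the complex Lyapunov exponent
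$$
\Lambda(E)\;=\;\gamma(E)+2\pi iL\,\big(\Nn(E)-\tfrac12\big)\,.
$$

\begin{theorem}\label{theo:spike}
Let $\EE\log\kappa=0$. There is a real constant $c$ such that, as $E\downarrow0$,
$$
\Lambda(E)\;=\;\frac{\sigma^2}{|\log E|+c-\frac{i\pi}{2}}+\frac{\varpi(\log E)+o(1)}{|\log E|^3}\,.
$$
For non-arithmetic laws $\varpi=0$. For arithmetic laws, $\varpi$ is a continuous complex function, periodic with the span as a period.
\end{theorem}

\begin{theorem}\label{theo:cross}
Given $K$ and $L$, there are $\nu_0,\delta,C>0$ such that the following holds for every law with $\nu\leq\nu_0$ satisfying the Hypothesis with constant $K$, and all $0<E<1/C$.

\vspace{.1cm}
\noindent{\rm (i)} With a remainder of modulus at most $C(\nu+|\log E|^{-1})$,
$$
\Nn(E)-\tfrac12\;=\;\frac{\gamma(0)\,\nu}{8L\,\sinh^2\big(\frac\nu2|\log E|\big)}\,\big(1+\mbox{\rm remainder}\big)\,.
$$
{\rm (ii)} If $|\EE\kappa^{is}|\leq1-1/K$ for all real $s\geq1$, there is a constant $c\in[-C,C]$ such that
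$$
\Big|\Lambda(E)-\gamma(0)\coth\Big(\tfrac\nu2\big(|\log E|+c-\tfrac{i\pi}2\big)\Big)\Big|\;\leq\;C\,E^\delta\,.
$$
For $\nu=0$ these expressions are read as limits with $\gamma(0)/\nu=\sigma^2/2$.
\end{theorem}

Every law with Cram\'er's condition satisfies the assumption of (ii) for some $K$. On the phase boundary it then follows that
\begin{equation}\label{eq:dyson}
\Nn(E)-\tfrac12=\frac{\sigma^2}{4L}\,\frac{1}{(|\log E|+c)^2+\frac{\pi^2}4}+\Oo(E^\delta)\,,\qquad
\gamma(E)=\frac{\sigma^2\,(|\log E|+c)}{(|\log E|+c)^2+\frac{\pi^2}4}+\Oo(E^\delta)\,.
\end{equation}
Thus one non-universal constant, given in \eqref{eq:c}, fixes both expansions to all orders in $1/|\log E|$.

Theorem~\ref{theo:gap} also has a consequence for the random field Ising chain. Its free energy is the Lyapunov exponent $\mathcal{L}(\epsilon)$ of i.i.d.\ copies of $\left(\begin{smallmatrix}1&\epsilon\\ \epsilon Z&Z\end{smallmatrix}\right)$.

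\begin{corollary}\label{cor:DH}
Let $\log Z$ be bounded and non-arithmetic, and $\EE Z^\alpha=1$ for some $\alpha>0$. There are a polynomial $P$ of degree less than $\alpha$ and a constant $C_Z>0$ such that, as $\epsilon\downarrow0$,
$$
\mathcal{L}(\epsilon)=P(\epsilon^2)+(-1)^{\lceil\alpha\rceil+1}\,\big(C_Z+o(1)\big)\,\epsilon^{2\alpha}\cdot\begin{cases}1\,,&\alpha\notin\mathbb{N}\,,\\ \log(1/\epsilon)\,,&\alpha\in\mathbb{N}\,.\end{cases}
$$
\end{corollary}

Let us compare these statements with earlier work. Off the boundary, \cite{DSS1} proves $\Nn(E)-\frac12=E^{\nu+o(1)}$, completing an upper bound of \cite{DS}. On the boundary, Dyson \cite{Dys} found an expression of the form \eqref{eq:dyson} for the IDOS of an exactly solvable chain. The leading term $\frac{\sigma^2}{4L}|\log E|^{-2}$ for general disorder is due to Kotowski and Vir\'ag \cite{KV} for $L=1$. It is obtained in \cite{DSS1} with error $\Oo(|\log E|^{-3})$, the order which Theorem~\ref{theo:spike} evaluates. For the Lyapunov exponent, \cite{DSS2} gives the leading term $\sigma^2/|\log E|$ with error $\Oo((\log|\log E|)^3|\log E|^{-2})$. The orders of magnitude in Theorem~\ref{theo:cross}(i) are discussed in a closing remark of \cite{DSS1}, and exact crossover formulas are known for continuum models with white noise \cite{BCGL,CGG}.

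The Ising chain corresponds to imaginary energies, where the matrices are positive and there is no rotation. In that setting and for centered disorder with a density, an analogue of \eqref{eq:dyson} is proved in \cite{GG,CGGH}. Collin \cite{Col} identifies the constant in it and reports a prediction of a periodic third order term for lattice disorder. Corollary~\ref{cor:DH} goes back to Derrida and Hilhorst \cite{DH}, and is the case of bounded $\log Z$ of the first part of Conjecture~1.2 in \cite{Hav}. It was proved in \cite{GGG} for $\alpha<1$ and smooth laws. For larger $\alpha$, Havret \cite{Hav} determined $P$ and bounded the remainder.

\vspace{.2cm}

The technique differs from that of \cite{DSS1}, where the dynamics is enclosed between a slower and a faster process. Such a comparison loses the behavior near the two fixed points, on which all the constants above depend. Here the affine dynamics near the fixed points is kept exactly and enters through test functions. Several ideas are borrowed. Matching two local descriptions is the idea of \cite{DH}, carried out for invariant measures in \cite{GGG,GG,CGGH}. Adding a coboundary to the Birkhoff sum is used in \cite{DSS2}, which also suggests working with complex Dyson-Schmidt variables. Section~\ref{sec:unbalanced} uses Goldie's implicit renewal method \cite{Gol}, and a product of two tail constants as in \eqref{eq:Qbar} is familiar from random walks in random environments \cite{ESZ}. The measure $dh$ of Section~\ref{sec:affine} is, in the balanced case, the invariant Radon measure of \cite{BBE}.

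Some questions are left open. Unbounded $\log\kappa$ is not treated, and it is not decided when $\varpi$ is non-constant. The results concern the IDOS, and pointwise asymptotics of its derivative for smooth disorder are not proved.

\section{Transfer matrices and Dyson-Schmidt variables}\label{sec:transfer}

Sorted by chirality, $H_N=\left(\begin{smallmatrix}0&D_N\\D_N^*&0\end{smallmatrix}\right)$, where $D_N$ is block triangular with diagonal blocks $M_n$ and hence invertible. Therefore
$$
\rho(\lambda)\;:=\;2L\,\big(\Nn(\sqrt\lambda)-\tfrac12\big)
$$
is the limiting number per cell of eigenvalues of $D_ND_N^*$ in $[0,\lambda]$. Let $\xi=-z^2$, let $u_0=0$, and let $u_n$ be the diagonal entry of $(D_nD_n^*+\xi)^{-1}$ at the vector $e_1$ of the $n$th cell. Then $zu_n$ is the corresponding entry of $(H_n-z)^{-1}$, and the Schur complement of $H_{n-1}-z$ in $H_n-z$ is
\begin{equation}\label{eq:schur}
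\begin{pmatrix}-z&M_n\\M_n^*&-z\end{pmatrix}-|t_n|^2\,z\,u_{n-1}\begin{pmatrix}0&0\\0&e_Le_L^*\end{pmatrix}\,.
\end{equation}
The rank one formulas for its inverse and its determinant give
\begin{equation}\label{eq:rec}
u_n=p_n^\xi+\frac{A_n^\xi\,u_{n-1}}{1+\xi q_n^\xi u_{n-1}}\,,\qquad
\det(D_nD_n^*+\xi)=\prod_{k=1}^n\det(M_kM_k^*+\xi)\,(1+\xi q_k^\xi u_{k-1})\,,
\end{equation}
where $p^\xi=e_1^*(MM^*+\xi)^{-1}e_1$, $q^\xi=|t|^2e_L^*(M^*M+\xi)^{-1}e_L$ and
$$
A^\xi=|t|^2\,\big(e_1^*M(M^*M+\xi)^{-1}e_L\big)\,\big(e_L^*(M^*M+\xi)^{-1}M^*e_1\big)\,.
$$
These coefficients are holomorphic near $\xi=0$, real for real $\xi$, and equal to $(A,p,q)+\Oo(|\xi|)$. The recursion is the M\"obius action of the transfer matrices
$$
T^\xi=(A^\xi)^{-1/2}\begin{pmatrix}B^\xi&p^\xi\\ \xi q^\xi&1\end{pmatrix}\,,\qquad B^\xi=A^\xi+\xi p^\xi q^\xi\,,
$$
and $\gamma(E)$ is their top Lyapunov exponent at $\xi=-E^2$. The dual variable $w_n=1/(\xi u_n)$ obeys the same recursion with coefficients
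$$
\big(A^\xi/(B^\xi)^2,\;q^\xi/B^\xi,\;p^\xi/B^\xi\big)=(A^\vee,p^\vee,q^\vee)+\Oo(|\xi|)\,.
$$

Let us fix some notation. All entries of both triples lie in $[1/K_1,K_1]$, with $K_1$ depending only on $K$. Put $\mu=\EE\log A$ and $\phi(s)=\EE A^s$. Let $\alpha$ be the nonzero real root of $\phi(s)=1$, or $\alpha=0$ if $\mu=0$. Then $\nu=2|\alpha|$, $\gamma(0)=|\mu|/2$ and $\alpha\mu\leq0$. In the arithmetic case $d$ denotes the span of $\log A$, which is twice that of $\log\kappa$.

We abbreviate $u=u_{n-1}$, $u'=u_n$, likewise for $w$, and $\Delta f=f(u')-f(u)$. Coefficients without index belong to the $n$th cell. They are independent of $u$, and $\EE'$ is the expectation over this cell alone. For a sequence $X_n$, let $\langle X\rangle$ be the limit of $\frac1N\sum_{n=2}^N\EE X_n$ along a fixed free ultrafilter. This average is linear, positive and shift invariant, and obeys H\"older's inequality. In particular, $\langle\Delta f\rangle=0$ whenever $f$ is bounded along the orbits.

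\begin{lemma}\label{lem:real}
Let $\xi=-\lambda$ with $\lambda>0$ small and outside a countable set. Then
$$
\rho(\lambda)=\big\langle\one[\lambda q^\xi u>1]\big\rangle=\big\langle\one[u>0>u']\big\rangle=\big\langle\one[w>0>w']\big\rangle\,.
$$
For each $r>0$ one has $\langle\one[u>r/\lambda]\rangle\leq C_r\,\rho(\lambda)$, and the same holds for $w$. For small $\nu$, the constant $C_r$ depends only on $r$ and $K$.
\end{lemma}

\begin{proof}
Exclude the jumps of $\rho$ and the countably many $\lambda$ at which, with positive probability, some $D_nD_n^*-\lambda$ is singular or some $u_n$, $n\geq1$, vanishes. For $z=\sqrt\lambda$ the first matrix in \eqref{eq:schur} has $L$ negative eigenvalues. The rank one perturbation changes this number only if $1-\lambda q^\xi u<0$. In that case $u>0$, so the number becomes $L+1$. Additivity of the inertia under Schur complements gives the first formula. If $\lambda q^\xi u>1$, then $u'<p^\xi-A^\xi/(\lambda q^\xi)<0$, while $0<\lambda q^\xi u<1$ implies $u'>0$. This gives the second formula. The third follows because $w$ and $u$ have opposite signs and sign changes alternate.

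Choose $\epsilon_0>0$ with $\PP(A>1+2\epsilon_0)\geq\epsilon_0$. For small $\nu$ this is possible with $\epsilon_0$ depending only on $K$, since $\sigma^2\geq1/K$. Suppose that $u>r/\lambda$ and that the next $k$ values of $A$ exceed $1+2\epsilon_0$. Then $u$ grows by a factor $1+\epsilon_0$ in each step until it changes sign, and for $k=k(r)$ large it must do so within these steps. Hence $\epsilon_0^k\langle\one[u>r/\lambda]\rangle\leq k\rho(\lambda)$. The argument for $w$ is the same.
\end{proof}

As $\rho$ is monotone and the asymptotic expressions in the theorems are continuous, countable exceptional sets can be ignored. For complex $\xi$ set, with principal logarithms,
$$
\Omega(\xi)=\int\log(\lambda+\xi)\,d\rho(\lambda)-\EE\log\det(MM^*)\,.
$$

\begin{lemma}\label{lem:complex}
Let $\xi$ be small with $\vartheta=\arg\xi\in(0,\pi)$. For $n\geq1$, the variables $u_n$ and $w_n$ stay in a compact subset of the sector $S=\{x\neq0:-\vartheta\leq\arg x\leq0\}$, and
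$$
\Omega(\xi)=\big\langle\log(1+\xi q^\xi u)\big\rangle+\Oo(|\xi|)\,.
$$
Moreover, $\Lambda(E)=\Omega(-E^2+i0)-\frac\mu2+\Oo(E^2)$, where for the imaginary part $E$ must not be a jump of $\Nn$.
\end{lemma}

\begin{proof}
The variable $u_n$ is an average of $1/(\lambda+\xi)$ over $\lambda\in[0,C]$, which proves the first claim. Similarly $\arg(\xi q^\xi)\in[0,\vartheta]$, so $|\arg(\xi q^\xi u)|\leq\vartheta$. The principal logarithms of all factors in \eqref{eq:rec} are therefore continuous in $\xi$ up to the positive axis. Taking logarithms gives the formula for $\Omega$.

One has $T_n^\xi\cdots T_1^\xi\binom01=\prod_{k\leq n}(A_k^\xi)^{-1/2}(1+\xi q_k^\xi u_{k-1})\binom{u_n}1$. By stationarity the independent vector $T_0^\xi\binom01$ has the same growth rate, which is thus the top Lyapunov exponent. For non-real $\xi$ it equals
$$
\re\Omega(\xi)-\tfrac12\EE\log|A^\xi|-\EE\log|\det(\one+\xi(MM^*)^{-1})|\,.
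$$
Both this expression and the Lyapunov exponent are subharmonic near $\xi=0$, so they also agree for real $\xi$ (the argument of \cite{CS}). Finally $\im\Omega(-\lambda+i0)=\pi\rho(\lambda)$ at points of continuity.
\end{proof}

\section{Rotation number in the unbalanced case}\label{sec:unbalanced}

This section proves Theorem~\ref{theo:gap}, and constants may depend on the law. By Lemma~\ref{lem:real} one may replace $u$ by $w$, so assume $\mu<0$ and $\alpha>0$. For $0<s<\alpha$ one has $\phi(s)<1$, hence $\EE U^s$ and $\EE V^s$ are finite. As $U,V\geq1/K_1$, it follows that $J_U(s)$ and $J_V(s)$ are finite for $\re s=\alpha$.

The tail asymptotics in the next lemma are classical \cite{Kes,Gri,Gol}. A proof is included because the local estimate and the rates are needed as well.

\begin{lemma}\label{lem:tail}
There is $\beta\in(0,\min\{\alpha,1\})$ such that for $y>0$ and $0<\eta\leq1$
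$$
\PP(V>y)\leq Cy^{-\alpha}\,,\qquad\PP\big(y\leq V\leq(1+\eta)y\big)\leq C\eta^\beta\min\{1,y^{-\alpha}\}\,.
$$
Moreover, $f(\tau):=e^{\alpha\tau}\PP(V>e^\tau)=f_\infty(\tau)+o(1)$ as $\tau\to\infty$. For non-arithmetic laws, $f_\infty=J_V(\alpha)/(\alpha\phi'(\alpha))$. For arithmetic laws, $f_\infty$ is continuous and $d$-periodic, with
$$
\frac1d\int_0^df_\infty(\tau)\,e^{(s-\alpha)\tau}\,d\tau=\frac{J_V(s)}{s\,\phi'(\alpha)}\,,\qquad s\in\alpha+\tfrac{2\pi i}d\,\mathbb{Z}\,.
$$
The error is exponentially small in the arithmetic case and under Cram\'er's condition.
\end{lemma}

\begin{proof}
Let $g(\tau)=e^{\alpha\tau}\PP(AV\leq e^\tau<AV+q)$, so that $\int g(\tau)e^{(s-\alpha)\tau}d\tau=J_V(s)/s$. Then $f(\tau)=g(\tau)+\EE[A^\alpha f(\tau-\log A)]$. On iterating this, the remainder $e^{\alpha\tau}\PP(A_1\cdots A_nV>e^\tau)$ tends to $0$. Hence $f=g*\mathcal{U}$, where $\mathcal{U}$ is the renewal measure of $\log A$ under the law tilted by $A^\alpha$, which has mean $\phi'(\alpha)>0$. Since $\mathcal{U}$ is bounded on unit intervals, so is the integral of $f$. Monotonicity of the tail then shows that $f$ is bounded.

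Let $\omega(\eta)=\sup_y\PP(y\leq V\leq(1+\eta)y)$. Write $V=V_n+A_1\cdots A_nV'$ with the $n$th partial sum $V_n$ and an independent copy $V'$ of $V$. There is $C_1$ with $V_1\leq C_1$ and $V_{n+1}\leq C_1V_n$. For $y\geq2C_1$, stop at the first $n$ with $V_n>y/(2C_1)$. Then $V_n\leq y/2$, so $y\leq V\leq(1+\eta)y$ confines $V'$ to an interval $[x,(1+2\eta)x]$. Therefore
\begin{equation}\label{eq:stop}
\PP\big(y\leq V\leq(1+\eta)y\big)\leq\PP\big(V>y/(2C_1)\big)\,\omega(2\eta)\leq Cy^{-\alpha}\omega(2\eta)\,.
\end{equation}
This is at most $\frac12\omega(2\eta)$ for $y$ above some $y_*$. For $y\leq y_*$, fix $n$ with $\PP(V_n>2y_*)>0$. On this event $V>(1+\eta)y$, and off it $V'\geq1/K_1$ is confined to an interval of length $C\eta$. Thus $\omega(\eta)\leq(1-1/C)\,\omega(C\eta)$. Iteration gives $\omega(\eta)\leq C\eta^\beta$, and \eqref{eq:stop} gives the local estimate.

Consequently $g$ is uniformly $\beta$-H\"older, vanishes near $-\infty$ and is $\Oo(e^{-\beta\tau})$. The key renewal theorem \cite[Chapter~XI]{Fel} gives the limit, with $f_\infty=\frac d{\phi'(\alpha)}\sum_jg(\cdot+jd)$ in the arithmetic case.

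For the rates we use Stone's theorem \cite{Sto} for bounded steps of positive mean. It states that $\mathcal{U}(\{jd\})=d/\phi'(\alpha)+\Oo(e^{-\delta j})$ in the arithmetic case, and $\mathcal{U}((-\infty,\tau])=\tau/\phi'(\alpha)+\mathrm{const}+\Oo(e^{-\delta\tau})$ under Cram\'er's condition. That condition survives the tilting. Indeed, it fails exactly if $(A_1/A_2)^{is_n}\to1$ in probability for some $s_n\to\infty$. The arithmetic rate is now immediate. In the other case, discard $g$ beyond $\tau/2$ and replace it elsewhere by a step function of mesh $e^{-\delta\tau/4}$.
\end{proof}

From now on $\xi=-\lambda$, $\Gamma=\log(1/\lambda)$ and $[x]=\min\{|x|,1/\lambda\}$. Put $u^*=u'-p^\xi$.

\begin{lemma}\label{lem:moment}
For $0<s<\alpha$ one has $\langle[u]^s\rangle\leq C_s\,(1+\lambda^{-s}\rho(\lambda))$.
\end{lemma}

\begin{proof}
Choose $\epsilon_0>0$ with $\theta_0:=(1+\epsilon_0)^{2s}\phi(s)<1$. There are $r>0$ and $R=C/\lambda\geq1/\lambda$ such that $u\leq r/\lambda$, negative values included, implies $|u^*|\leq(1+\epsilon_0)A|u|$ and $|u'|\leq R$. Thus $W(x)=\min\{|x|,R\}^s$ satisfies $\EE'W(u')\leq\theta_0W(u)+C$ for $u\in[-R,r/\lambda]$. The complement of this interval has frequency at most $C\rho$ by Lemma~\ref{lem:real}, since $u'<-R$ requires $u>r/\lambda$. Hence $\langle W\rangle\leq\theta_0\langle W\rangle+C+CR^s\rho$.
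\end{proof}

The test function for this section is $\Phi(x)=\PP(\lambda xV>1)$, $x\in\mathbb{R}$. By Lemma~\ref{lem:tail}, for $x<x'$ and $x'>0$,
\begin{equation}\label{eq:Phi}
0\leq\Phi(x')-\Phi(x)\leq C(\lambda[x'])^\alpha(1-x/x')^\beta\leq C\lambda^\alpha[x']^{\alpha-\beta}(x'-x)^\beta\,.
\end{equation}

\begin{proposition}\label{prop:master}
For some $\delta>0$, $\;\rho(\lambda)=\EE\big[\Phi(AU+p)-\Phi(AU)\big]+\Oo(\lambda^{\alpha+\delta})$.
\end{proposition}

\begin{proof}
For $v>0$ one has $1-\lambda u(q^\xi+A^\xi v)=(1-\lambda q^\xi u)(1-\lambda u^*v)$. If the first factor is negative, then $u^*<0$ and the second factor is positive. Hence
$$
\one\big[\lambda u(q^\xi+A^\xi v)>1\big]=\one[\lambda q^\xi u>1]+\one[\lambda u^*v>1]\,.
$$
Insert an independent copy of $V$ for $v$. As $q+AV$ has the law of $V$, the conditional expectation of the left side given $u$ lies between the values $\Phi((1\pm C\lambda)u)$. Let $s=\alpha-\beta/2$. Using \eqref{eq:Phi}, Lemma~\ref{lem:real} and $\langle\Phi(u)\rangle=\langle\Phi(u')\rangle$, one finds
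\begin{equation}\label{eq:flux}
\rho(\lambda)=\big\langle\Phi(u')-\Phi(u^*)\big\rangle+\Oo\big(\lambda^{\alpha+\beta/2}\langle[u]^s\rangle\big)\,.
\end{equation}
By \eqref{eq:Phi} and Lemma~\ref{lem:moment} this gives $\rho\leq C\lambda^\alpha(1+\lambda^{-s}\rho)$. Therefore $\rho\leq C\lambda^\alpha$ and $\langle[u]^s\rangle\leq C$.

Let $U_n=p_n+A_nU_{n-1}$ be the stationary affine recursion, so that $U_n$ has the law of $U$. If $|u|\leq\lambda^{-1/4}$, then $u'=Au+p+\Oo(\lambda^{1/2})$. Let $k=\lceil\Gamma^2\rceil$. Outside an event of frequency $Ck\lambda^{s/4}$, all of $u_{n-k},\dots,u_{n-1}$ are bounded by $\lambda^{-1/4}$, and then
$$
|u_n-U_n|\leq A_n\cdots A_{n-k+1}\,(\lambda^{-1/4}+U_{n-k})+C\lambda^{1/2}\sum_{j=0}^{k-1}A_n\cdots A_{n-j+1}\,.
$$
For $0<s'<\min\{1,\alpha\}$, the moment of order $s'$ of the right side is $\Oo(\lambda^{s'/2})$. So the event $|u_n-U_n|>\lambda^{1/4}$ has frequency $\Oo(\lambda^{\delta'})$ for some $\delta'>0$.

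Off this event, \eqref{eq:Phi} shows that $\Phi(u')-\Phi(u^*)$ and $\Phi(U_n)-\Phi(U_n-p_n)$ differ by at most $C\lambda^{\alpha+\beta/4}(1+U_n)^{\alpha-\beta}$. On it, they are bounded by $C\lambda^\alpha[u']^{\alpha-\beta}$ and $C\lambda^\alpha U_n^{\alpha-\beta}$, and H\"older's inequality applies because $\alpha-\beta<s$. Inserting this in \eqref{eq:flux} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:gap}]
For $x>0$ one has $\Phi(x)=(\lambda x)^\alpha f(\Gamma-\log x)$. Define $\Phi_\infty$ in the same way with $f_\infty$. Passing to the limit in \eqref{eq:Phi} shows $0\leq\Phi_\infty(x')-\Phi_\infty(x)\leq C\lambda^\alpha(x')^{\alpha-\beta}(x'-x)^\beta$. Hence
$$
Q_*(\Gamma)=\lambda^{-\alpha}\,\EE\big[\Phi_\infty(AU+p)-\Phi_\infty(AU)\big]
$$
is finite and continuous, and it is constant or $d$-periodic. Splitting the expectations at $AU+p=R$ gives, for all $R\geq1$,
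$$
|\lambda^{-\alpha}\rho(\lambda)-Q_*(\Gamma)|\leq C\lambda^\delta+CR^{-\beta/2}+CR^\alpha\sup_{\tau\geq\Gamma-\log R}|f(\tau)-f_\infty(\tau)|\,.
$$
This yields the convergence, and the rate if $R$ is a small power of $1/\lambda$. Set $Q(\log E)=Q_*(2|\log E|)/(2L)$. In the non-arithmetic case $Q=\overline Q$. In the arithmetic case Fubini's theorem gives
\begin{equation}\label{eq:fourier}
\frac1d\int_0^dQ_*(\Gamma)\,e^{(s-\alpha)\Gamma}\,d\Gamma=\frac{J_U(s)J_V(s)}{s\,\phi'(\alpha)}\,,\qquad s\in\alpha+\tfrac{2\pi i}d\,\mathbb{Z}\,,
\end{equation}
so $Q$ has mean $\overline Q>0$. Finally $e^{-\alpha\Gamma}Q_*(\Gamma)$ is non-increasing because $\rho$ is monotone. A zero of $Q_*$ would therefore force $Q_*\equiv0$.
\end{proof}

\noindent{\bf Example:} Let $L=1$ and $M=1$, and let $A=t^2$ equal $e^d$ or $e^{-d}$ with probabilities $\frac13$ and $\frac23$. For $s=(\log2+2\pi i)/d$ one has $\re s=\alpha$ and $J_U(s)=J_V(s)=\EE[(1+V)^s-V^s]$. Here $V=\sum_{n\geq1}e^{dS_n}$ with a biased simple random walk $S_n$. Let $d\to\infty$. On the event $\max_{n\geq1}S_n=-1$, which has probability $\frac13$, the bounded integrand tends to $1-\frac12$. Otherwise $V\geq1$ and the integrand is at most $|s|$ in modulus. So $J_U(s)\to\frac16$, and by \eqref{eq:fourier} the amplitude $Q$ is not constant for large $d$. \hfill$\diamond$

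\section{Martingales for the affine dynamics}\label{sec:affine}

For small $\nu$ both fixed points matter. This section constructs a function $F$ such that $F(x_n)-n$ is a martingale for $x_n=A_nx_{n-1}+p_n$. Everything applies to both triples in \eqref{eq:triple}, and objects built from the second one carry the sign $\vee$. Here and in Section~\ref{sec:match}, $|\alpha|$ is sufficiently small, and all constants depend only on $K$ and $L$.

Write $\phi(s)-1=s(s-\alpha)\varphi(s)$ with an entire function $\varphi$. As $\phi''\geq1/C$ on $[-1,1]$, also $\varphi\geq1/C$ there. Note that $\mu=-\alpha\varphi(0)$, $\alpha^\vee=-\alpha$ and $\varphi^\vee(0)=\varphi(0)$, and that $\varphi(0)=2\sigma^2$ if $\alpha=0$. Put
$$
a=\max\{\alpha,0\}\,,\qquad b(y)=\frac{y^\alpha-1}\alpha\quad(b=\log\mbox{ if }\alpha=0)\,,\qquad y_1=\tfrac12K_1^{-2}\,.
$$
Then $\EE\,b(Ay)=b(y)$. The letter $\beta$ now denotes a new exponent.

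\begin{lemma}\label{lem:h}
There is $\beta\in(0,\frac14)$ such that for $|\alpha|\leq\beta/8$ there exists a non-decreasing function $h$ on $\mathbb{R}$ which vanishes on $(-\infty,2y_1]$ and satisfies $h(y)=\EE\,h(Ay-p)$ as well as
\begin{align}
h(y)&=b(y)+\Oo(y^a)\,,&&y\geq1\,,\label{eq:hsize}\\
h(y')-h(y)&\leq C(y'-y)^\beta(1+y)^{a-\beta}\,,&&0\leq y\leq y'\,.\label{eq:hreg}
\end{align}
\end{lemma}

\begin{proof}
Let $y_0=y_1/K_1$ and $\tilde y=\max\{y,y_0\}$. Define $h_0(y)=b(\tilde y/y_0)$ and $h_{n+1}(y)=\EE\,h_n(Ay-p)$. For $y\leq2y_1$ one has $Ay-p\leq0$, so $h_n(y)=0$ for $n\geq1$. For $y\geq y_1$ one has $Ay\geq y_0$, so $h_1(y)\leq\EE\,b(Ay/y_0)=h_0(y)$. Hence $h_n$ decreases to a non-decreasing solution $h\leq h_0$.

For a lower bound, note that $g(y)=b(y)+y^{-1/2}$ increases on $[1,\infty)$. Since $\phi(-\frac12)\geq1+1/C$, there is $R$ such that for $y\geq R$ one has $Ay-p\geq1$ and
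$$
\EE\,g(Ay-p)\geq b(y)-Cy^{\alpha-1}+\phi(-\tfrac12)\,y^{-1/2}\geq g(y)\,.
$$
Thus $\underline h(y)=g(\max\{y,R\})-g(R)$ satisfies $\underline h(y)\leq\EE\,\underline h(Ay-p)$ and $\underline h\leq h_0$. So $\underline h\leq h\leq h_0$, which gives \eqref{eq:hsize}.

Next let $W(y)=\tilde y^{a-\beta}\big(2-(y_0/\tilde y)^{1/2}\big)$. For $y\geq y_1$, the ratio of $Ay$ to $\max\{Ay-p,y_0\}$ lies in $[1,1+C/y]$. Hence $W(Ay-p)\leq(1+C\beta/y)W(Ay)$. Moreover $\phi(a)=1$ and $\phi(a-\frac12)\geq1+1/C$ give $\EE\,A^\beta W(Ay)\leq(1-y^{-1/2}/C)W(y)$. These constants do not depend on $\beta$. So one can fix $\beta$ such that
\begin{equation}\label{eq:W}
\EE\,A^\beta W(Ay-p)\leq W(y)\,,\qquad y\geq y_1\,.
\end{equation}
We claim that $h_n(y')-h_n(y)\leq C_*(y'-y)^\beta W(y)$ for all real $y\leq y'$ and all $n$. For $n=0$ the difference equals $(\tilde y/y_0)^\alpha b(\tilde y'/\tilde y)$, and $b(x)\leq C(x-1)^\beta$ for $x\geq1$. For $y\geq y_1$ the induction step is \eqref{eq:W}. For $y<y_1$ and $n\geq1$, either $h_n(y')=0$, or $y'>2y_1$ and $h_n(y')\leq h_0(y')\leq C(y'-y)^\beta$. As $W(y)\geq1/C$ in this range, the claim holds for large $C_*$. This proves \eqref{eq:hreg}.
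\end{proof}

The equation for $h$ says that the measure $dh$ is invariant under $y\mapsto(y+p)/A$. Let $k$ be a function on a sector such that $k(Ax)-k(x)$ does not depend on $x$, and suppose that the following integral converges absolutely:
$$
Y_k(x)=\int\big(k(x+y)-k(y)\big)\,dh(y)\,.
$$
Substituting $(y+p)/A$ for $y$ gives $Y_k(x)=\EE\int\big(k(Ax+p+y)-k(p+y)\big)dh(y)$, that is,
\begin{equation}\label{eq:Yk}
\EE\,Y_k(Ax+p)=Y_k(x)+\EE\,Y_k(p)\,.
\end{equation}

The invariance also controls the Mellin transform $\hat h(s)=\int_0^\infty h(y)y^{-s-1}dy$, $\re s>a$. It gives $\hat h(s)=\EE\,A^s\int_0^\infty h(y)(y+p)^{-s-1}dy$, and hence
\begin{equation}\label{eq:I}
(\phi(s)-1)\,\hat h(s)=I(s):=\EE\,A^s\int_0^\infty h(y)\big(y^{-s-1}-(y+p)^{-s-1}\big)\,dy\,.
\end{equation}
The function $I$ is holomorphic for $\re s>-\frac12$, with $|I(s)|\leq C(1+|s|)$ for $|\re s|<\frac12$. By \eqref{eq:hsize}, $\hat h(s)=\frac1{s(s-\alpha)}+\Oo(\frac1{s-a})$ as $s\downarrow a$. Therefore $I(a)=\varphi(a)(1+\Oo(|\alpha|))$, and so
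\begin{equation}\label{eq:I0}
I(0)=\varphi(0)\,(1+\Oo(|\alpha|))\,.
\end{equation}
Integration by parts shows $I(0)=\EE\,Y_{\log}(p)$. Now define on $\mathbb{C}\setminus(-\infty,0]$
\begin{equation}\label{eq:F}
F(x)=\frac{Y_{\log}(x)}{I(0)}=\frac1{I(0)}\int_0^\infty\frac{x\,h(y)}{y(x+y)}\,dy\,,\qquad\mbox{so that}\qquad\EE\,F(Ax+p)=F(x)+1\,.
\end{equation}

\begin{lemma}\label{lem:Freg}
For $|x|\geq y_1$ and $\theta=\pi-|\arg x|$,
\begin{equation}\label{eq:Fprime}
I(0)\,xF'(x)=h(|x|)+\Oo(|x|^a\theta^{\beta-1})\,.
\end{equation}
The function $F$ extends continuously to the closed lower half-plane. There, $|x'-x|\leq\eta(1+|x|)$ with small $\eta$ implies
\begin{equation}\label{eq:Freg}
|F(x')-F(x)|\leq C\eta^\beta(1+|x|)^a\log(2+|x|)\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\int_0^\infty x(x+y)^{-2}dy=1$, the error in \eqref{eq:Fprime} equals $\int_0^\infty x\,(h(y)-h(|x|))\,(x+y)^{-2}dy$. Use $|x+y|\geq(|y-|x||+\theta|x|)/C$ and \eqref{eq:hreg}. The range $y\leq|x|/2$ contributes $\Oo(|x|^a)$, and the range $y\geq|x|/2$ contributes $\Oo(|x|^a\theta^{\beta-1})$. On $|x|\leq y_1$ the derivative $F'$ is bounded. Elsewhere, integrate \eqref{eq:Fprime} along a path from $x$ to $x'$ which first moves away from the negative axis by an angle $\eta$. This gives \eqref{eq:Freg}.
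\end{proof}

The formula $\frac x{x+y}=\frac1{2\pi i}\int\frac\pi{\sin\pi s}(x/y)^sds$ and \eqref{eq:I} give, with integration along any line $\re s\in(a,1)$,
\begin{equation}\label{eq:mellin}
F(x)=\frac1{2\pi i}\int\frac{G(s)\,x^s}{s^2(s-\alpha)}\,ds\,,\qquad G(s)=\frac{\pi s}{\sin\pi s}\;\frac{I(s)}{I(0)\,\varphi(s)}\,.
\end{equation}
On a disc $|s|\leq s_0$ of fixed radius, $G$ is holomorphic with $1/C\leq|G|\leq C$, and $G(0)=1/\varphi(0)$. Let $F_0(x)$ be the sum of the residues at $0$ and $\alpha$ of the integrand. Computing them gives
\begin{equation}\label{eq:F0}
xF_0'(x)=\frac{b(e^{c_1}x)}{\varphi(0)}\,,\qquad c_1=\frac1\alpha\log\frac{G(\alpha)}{G(0)}\,,
\end{equation}
where $c_1=G'(0)/G(0)$ if $\alpha=0$. The constant $c_1$ is real and $|c_1|\leq C$.

\begin{lemma}\label{lem:cramer}
Under the assumption of {\rm Theorem~\ref{theo:cross}(ii)} there is $\delta>0$ such that, for $|\alpha|\leq\delta$, one has $|F(x)-F_0(x)|\leq C|x|^{-\delta}$ for $|x|\geq1$ in the closed lower half-plane.
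\end{lemma}

\begin{proof}
The inequality $1-|\phi(2i\tau)|^2\leq4(1-|\phi(i\tau)|^2)$ for characteristic functions extends the assumption to $|\phi(i\tau)|\leq1-1/C$ for $|\tau|\geq s_0/2$. Since $\phi'$ is bounded on vertical strips, there is $\delta_0\in(0,s_0/2)$ with $|\phi(s)-1|\geq1/C$ for $|\re s|\leq\delta_0$ and $|\im s|\geq s_0/2$. For $|\alpha|\leq\delta_0/2$, move the line in \eqref{eq:mellin} from $\re s=\delta_0$ to $\re s=-\delta_0$. Only the poles $0$ and $\alpha$ are crossed. On the new line the integrand is at most $C(1+|s|)e^{-\theta|\im s|}|x|^{-\delta_0}$, so $|F-F_0|\leq C\theta^{-2}|x|^{-\delta_0}$.

This suffices for $\theta\geq|x|^{-\delta_0/4}$. For smaller $\theta$, rotate $x$ by the angle $|x|^{-\delta_0/4}$. By \eqref{eq:Freg} and \eqref{eq:F0}, this changes $F-F_0$ by at most $C|x|^{a-\beta\delta_0/4}\log(2+|x|)$. Take $\delta=\beta\delta_0/12$.
\end{proof}

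\section{Matching across the transition}\label{sec:match}

Let $\xi$ be small with $\vartheta=\arg\xi\in(0,\pi)$. All estimates will be uniform in $\vartheta$. Put
$$
\ell=-\log\xi=\log u+\log w\,,\qquad\Gamma=\re\ell\,,\qquad\varepsilon=|\xi|^{\beta/7}\,,\qquad X=\log(1+\xi q^\xi u)\,.
$$
For $|u|\leq|\xi|^{-2/3}$, the recursion \eqref{eq:rec} gives
\begin{equation}\label{eq:left}
|u'-(Au+p)|\leq C|\xi|^{1/3}(1+|Au+p|)\,,\qquad X=\Oo(|\xi|^{1/3})\,.
\end{equation}
For $|w|\leq|\xi|^{-2/3}$, that is $|u|\geq|\xi|^{-1/3}$, one has
\begin{equation}\label{eq:right}
\begin{gathered}
|w'-(A^\vee w+p^\vee)|\leq C|\xi|^{1/3}(1+|A^\vee w+p^\vee|)\,,\\
X+\Delta\log u=\log(B^\xi+p^\xi/u)=\log A+\Oo(|\xi|^{1/3})\,.
\end{gathered}
\end{equation}
The branch in the last line is the principal one. Indeed, $\im X$ lies between $0$ and $\arg(\xi q^\xi)+\arg u$, so $\im X-\arg u\in[0,\vartheta]$, while $\arg u'\in[-\vartheta,0]$. By \eqref{eq:F} and \eqref{eq:Freg}, $\EE'\Delta F(u)=1+\Oo(\varepsilon)$ in the first region and $\EE'\Delta F^\vee(w)=1+\Oo(\varepsilon)$ in the second. Hence, for any bounded choice of a complex number $\Omega_*$, the functions
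\begin{equation}\label{eq:Psi}
\Psi_-(u)=\Omega_*F(u)\,,\qquad\Psi_+(u)=\log u+(\Omega_*-\mu)F^\vee(w)+\mathrm{const}
\end{equation}
satisfy the assumption of the next lemma.

\begin{lemma}\label{lem:match}
Let $\Psi_\pm$ be continuous on $S$. Suppose that $\EE'[X+\Delta\Psi_-]=\Omega_*+\Oo(\varepsilon)$ when $|u|\leq|\xi|^{-2/3}$, and $\EE'[X+\Delta\Psi_+]=\Omega_*+\Oo(\varepsilon)$ when $|u|\geq|\xi|^{-1/3}$. Let $m$ be the supremum of $|\Psi_+-\Psi_-|$ on $\mathcal{B}=\{x\in S:|\xi|^{-1/4}\leq|x|\leq|\xi|^{-3/4}\}$. Then
$$
|\Omega(\xi)-\Omega_*|\leq C(m+\varepsilon)\,.
$$
If $\mu=0$ and $m\leq1$, then $|\Omega(\xi)-\Omega_*|\leq C(m\,\Gamma^{-2}+\sqrt\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\chi$ and $\chi_1$ be fixed smooth functions of $\log|u|/\Gamma$ with values in $[0,1]$. Take $\chi=0$ below $0.45$ and $\chi=1$ above $0.55$. Take $\chi_1=1$ on $[0.4,0.6]$, with support in $[0.35,0.65]$. By \eqref{eq:left} and \eqref{eq:right}, their increments vanish unless $u,u'\in\mathcal{B}$, and there $\Delta\log|u|=\log A+\Oo(|\xi|^{1/4})$. So the increments are $\Oo(\Gamma^{-1})$, and for $\mu=0$ their conditional means are $\Oo(\Gamma^{-2})$.

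Put $\Dd=\Psi_+-\Psi_-$ and $\Psi=\Psi_-+\chi\Dd$. Then
$$
\Delta\Psi=(1-\chi(u))\,\Delta\Psi_-+\chi(u)\,\Delta\Psi_++\Dd(u')\,\Delta\chi\,.
$$
As $\langle\Delta\Psi\rangle=0$, Lemma~\ref{lem:complex} gives $\Omega(\xi)=\Omega_*+\langle\Dd(u')\Delta\chi\rangle+\Oo(\varepsilon)$. This proves the first bound.

Now let $\mu=0$. Then $\langle\Dd(u)\Delta\chi\rangle=\Oo(m\Gamma^{-2})$, and $\langle\Delta\Dd\,\Delta\chi\rangle$ remains to be estimated. This is done by an energy inequality of Caccioppoli type. Let $f=\chi_1\Dd$ and $\mathcal{E}^2=\langle|\Delta f|^2\rangle$. From $\langle\Delta|f|^2\rangle=0$ one gets $\mathcal{E}^2=-2\re\langle\overline{f(u)}\,\EE'\Delta f\rangle$. Insert
$$
\Delta f=\chi_1(u)\,\Delta\Dd+\Dd(u)\,\Delta\chi_1+\Delta\Dd\,\Delta\chi_1\,.
$$
On the support of $\chi_1$ both assumptions hold, so $\EE'\Delta\Dd=\Oo(\varepsilon)$ there. Also $|f(u)|\leq m\chi_1(u)$ and $\chi_1(u)|\Delta\Dd|\leq|\Delta f|+Cm/\Gamma$. Therefore
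$$
\mathcal{E}^2\leq Cm\,(\varepsilon+m\Gamma^{-2}+\mathcal{E}\,\Gamma^{-1})\,,
$$
which gives $\mathcal{E}\leq C(m/\Gamma+\sqrt\varepsilon)$. Since $\Delta\Dd=\Delta f$ whenever $\Delta\chi\neq0$, it follows that $|\langle\Delta\Dd\,\Delta\chi\rangle|\leq C\mathcal{E}/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cross}(ii)]
Set $c=\frac12(c_1+c_1^\vee)$ and
\begin{equation}\label{eq:Omega*}
\Omega_*=\frac{\varphi(0)\,\alpha}{e^{\alpha(\ell+2c)}-1}\qquad\Big(\Omega_*=\frac{\varphi(0)}{\ell+2c}\;\mbox{ if }\alpha=0\Big)\,,
\end{equation}
which is bounded for large $\Gamma$. Replace $F,F^\vee$ by $F_0,F_0^\vee$ in \eqref{eq:Psi}. By \eqref{eq:F0}, the derivative of $\Psi_+-\Psi_-$ with respect to $\log u$ then becomes
$$
\frac{(e^{c_1}u)^\alpha}{\mu}\Big(\Omega_*-(\Omega_*-\mu)\,e^{-\alpha(\ell+2c)}\Big)\quad\mbox{if }\alpha\neq0\,,\qquad1-\frac{\Omega_*(\ell+2c)}{\varphi(0)}\quad\mbox{if }\alpha=0\,.
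$$
Both expressions vanish. So for a suitable constant in \eqref{eq:Psi},
\begin{equation}\label{eq:mismatch}
\Psi_+-\Psi_-=(\Omega_*-\mu)\,(F^\vee-F_0^\vee)(w)-\Omega_*\,(F-F_0)(u)\,.
\end{equation}
On $\mathcal{B}$ both $|u|$ and $|w|$ are at least $|\xi|^{-1/4}$. Hence $m\leq C|\xi|^{\delta/4}$ by Lemma~\ref{lem:cramer}, and Lemma~\ref{lem:match} bounds $\Omega(\xi)-\Omega_*$ by a power of $|\xi|$. Let $\xi\to-E^2$, so that $\ell\to2|\log E|-i\pi$. As $\Omega_*-\frac\mu2=\gamma(0)\coth(\frac\nu4(\ell+2c))$, Lemma~\ref{lem:complex} gives the claim.
\end{proof}

For $\alpha=0$ one has $\int y^{-s}dh(y)=s\hat h(s)=\frac1s+c_1+\Oo(s)$, so that on the phase boundary
\begin{equation}\label{eq:c}
c=\lim_{s\downarrow0}\Big(\frac12\int y^{-s}\,d(h+h^\vee)(y)-\frac1s\Big)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:cross}(i)]
Here $\xi=-\lambda$ is real and $\Gamma=\log(1/\lambda)$. Put $\Theta=\int_0^\Gamma\cosh(\alpha\tau)\,d\tau$. By \eqref{eq:hsize} and \eqref{eq:Fprime}, $0\leq xF'(x)\leq C\Theta$ for $0<x\leq C/\lambda$, and
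\begin{equation}\label{eq:Fvalue}
F(1/\lambda)=\frac1{I(0)}\int_0^\Gamma b(e^\tau)\,d\tau+\Oo(\Theta)\,.
\end{equation}
Choose $r$ so small that $0<u\leq r/\lambda$ implies $u'=(Au+p)(1+\Oo(\lambda+\lambda u))$ with the last factor in $[\frac12,2]$. Choose $R=C/\lambda$ so large that then $u,u'\leq R$, and put $x^\flat=\min\{\max\{x,0\},R\}$.

The increment of $\lambda u^\flat$ has conditional mean at least $\lambda u/C$ for $0<u\leq r/\lambda$, because $\phi(1)\geq1+1/C$. It is non-negative for $u<0$, and it is always bounded. Lemma~\ref{lem:real} therefore gives $\langle\lambda u\,\one[0<u\leq r/\lambda]\rangle\leq C\rho$.

Next consider the increment of $F(u^\flat)$. For $0<u\leq r/\lambda$ its conditional mean is $1+\Oo(\Theta(\lambda+\lambda u))$. For $u>r/\lambda$ it equals $-F(1/\lambda)\one[u'<0]+\Oo(\Theta)$. For $u<0$ it is $\Oo(\one[u'>0])$, since then $u'\leq p^\xi$. Its average vanishes, so by Lemma~\ref{lem:real}
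$$
\langle\one[u>0]\rangle=\rho\,\big(F(1/\lambda)+\Oo(\Theta)\big)+\Oo(\lambda\Theta)\,.
$$
The same holds for $w$ and $F^\vee$, and exactly one of $u,w$ is positive. Adding the two identities and using \eqref{eq:I0}, \eqref{eq:Fvalue} and $\lambda\Theta\leq\sqrt\lambda$, one obtains
$$
1+\Oo(\sqrt\lambda)=\rho\,\Big(\frac{4\sinh^2(\alpha\Gamma/2)}{\alpha^2\varphi(0)}\,\big(1+\Oo(|\alpha|)\big)+\Oo(\Theta)\Big)\,.
$$
The ratio of $\Theta$ to $4\alpha^{-2}\sinh^2(\alpha\Gamma/2)$ is $\frac\alpha2\coth(\frac{\alpha\Gamma}2)\leq|\alpha|+1/\Gamma$. Since $\alpha^2\varphi(0)=\gamma(0)\nu$, the claim follows.
\end{proof}

\section{The balanced case without smoothness}\label{sec:balanced}

This section proves Theorem~\ref{theo:spike}. Now $\alpha=\mu=0$ and the law is fixed, so that $I(0)=\varphi(0)=2\sigma^2$. The following replaces Lemma~\ref{lem:cramer}.

\begin{lemma}\label{lem:general}
As $|x|\to\infty$, one has $F(x)=F_0(x)+\mathfrak r(x)+o(1)$ uniformly in the closed lower half-plane. For non-arithmetic laws $\mathfrak r=0$. For arithmetic laws, $\mathfrak r$ is a uniformly $\beta$-H\"older function of $\log x$ with $\mathfrak r(e^dx)=\mathfrak r(x)$.
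\end{lemma}

\begin{proof}
By \eqref{eq:hsize}, \eqref{eq:Fprime} and \eqref{eq:F0}, $x(F-F_0)'(x)=\Oo(\theta^{\beta-1})$ for $|x|\geq1$. So $F-F_0$ is uniformly $\beta$-H\"older in $\log x$ up to the negative axis, and Lipschitz in $\log x$ on the positive axis.

Let the law be non-arithmetic. Then $\phi(i\tau)\neq1$ for real $\tau\neq0$, so $G$ has no pole on the imaginary axis. For $0<\re s<1$ one has $\int_{\mathbb{R}}F(e^\tau)e^{-s\tau}d\tau=G(s)/s^3$, and the part $\tau<0$ of this integral is holomorphic for $\re s<1$. The Laplace transform of the polynomial $F_0(e^\tau)$ is the principal part of $G(s)/s^3$ at $0$. Hence the Laplace transform of $(F-F_0)(e^\tau)$, $\tau\geq0$, extends holomorphically across the whole imaginary axis. By the Ingham-Karamata theorem (see \cite{DV}), a Lipschitz function with this property tends to $0$. The translates of $F-F_0$ in the variable $\log x$ are equicontinuous. Each of their limit points is holomorphic and vanishes on the real line, hence identically. This gives uniform convergence.

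Let the law be arithmetic. Then $\phi$ has period $2\pi i/d$, and in a thin strip $|\re s|\leq\delta_0$ the zeros of $\phi-1$ are the points of $\frac{2\pi i}d\mathbb{Z}$. By \eqref{eq:hsize}, $\hat h(s)-s^{-2}=\Oo(1/\re s)$ for $0<\re s<1$. So at the nonzero ones among these points, $\hat h$ has at most simple poles with bounded residues. Move the line in \eqref{eq:mellin} to $\re s=-\delta_0$, using horizontal segments midway between the poles. This gives $F=F_0+\mathfrak r+\Oo(\theta^{-2}|x|^{-\delta_0})$, where $\mathfrak r$ is a series in the powers $x^{2\pi ij/d}$ converging for $|\arg x|<\pi$. The uniform H\"older bound passes to $\mathfrak r$ and extends the convergence to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:spike}]
For non-arithmetic laws, use \eqref{eq:Psi} with $\Omega_*=2\sigma^2/(\ell+2c)$. By \eqref{eq:mismatch} and Lemma~\ref{lem:general}, $m=o(\Gamma^{-1})$. Lemma~\ref{lem:match} gives $\Omega(\xi)=\Omega_*+o(\Gamma^{-3})$, and Lemma~\ref{lem:complex} concludes.

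For arithmetic laws, \eqref{eq:mismatch} contains the periodic function
$$
k(u)=k^\vee(w)=\mathfrak r^\vee(w)-\mathfrak r(u)\,,\qquad u\in S\,,\quad w=1/(\xi u)\,,
$$
which has to be removed by a corrector. Uniformly in $\xi$, the function $k$ is bounded, satisfies $k(Ax)=k(x)$, and obeys $|k(x')-k(x)|\leq C(|x'-x|/|x|)^\beta$ on $S$. The sector $S$ is stable under adding positive numbers, and $dh$ has bounded mass on the intervals $[y,2y]$. Thus $Y=Y_k$ is defined on $S$, and $|Y(x)|\leq C\log(2+|x|)$. It has three further properties.

First, $\EE\,Y(Ax+p)=Y(x)$. Indeed, for the affine recursion started at $x_0=1$, identity \eqref{eq:Yk} gives $\EE\,Y(x_n)=Y(1)+n\,\EE\,Y(p)$. On the other hand $\EE\log(2+x_n)=\Oo(\sqrt n)$ by Doob's inequality. Hence $\EE\,Y(p)=0$.

Second, let $x,x'\in S$ with $|x'-x|\leq\eta(1+|x|)$ and $\eta$ small. By \eqref{eq:hreg}, the set of $y$ with $|x+y|\leq\sqrt\eta\,(1+|x|)$ has $dh$-mass at most $C\eta^{\beta/2}$. Using the H\"older bound for $k$ on its complement gives $|Y(x')-Y(x)|\leq C\eta^{\beta/2}\log(2+|x|)$. With \eqref{eq:left} it follows that $\EE'\Delta Y(u)=\Oo(\varepsilon)$ for $|u|\leq|\xi|^{-2/3}$.

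Third, the H\"older bound gives $Y(x)=\int_0^{|x|}(k(x)-k(y))\,dh(y)+\Oo(1)$ for $|x|\geq1$. On the lower side of the negative axis, $\im F(-y)=-\pi h(y)/I(0)$. So by Lemma~\ref{lem:general}, $h(y)-\log y$ is asymptotic to a continuous $d$-periodic function of $\log y$. Therefore the measures $\frac1d\,dh(e^{nd}\,\cdot\,)$ on $[1,e^d]$ converge weakly to a probability measure $\mathfrak p$. As the functions $k$ are equicontinuous, uniformly in $\xi$
$$
Y(x)=(k(x)-\bar k)\log x+o(\log|x|)\,,\qquad\bar k=\int k\,d\mathfrak p\,.
$$

Define $Y^\vee$, $\mathfrak p^\vee$ and $\bar k^\vee$ in the same way from $k^\vee$ and $h^\vee$, and put
$$
\omega(\ell)=\bar k-\bar k^\vee=\int\big(\mathfrak r^\vee(e^\ell/y)-\mathfrak r(y)\big)\,\mathfrak p(dy)+\int\big(\mathfrak r(e^\ell/y)-\mathfrak r^\vee(y)\big)\,\mathfrak p^\vee(dy)\,.
$$
This function is continuous and $d$-periodic on the closed strip $-\pi\leq\im\ell\leq0$. On $\mathcal{B}$ one has, with constants independent of $u$,
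\begin{align*}
F^\vee(w)-F(u)&=k(u)-\frac{\ell+2c}{2\sigma^2}\,\log u+\mathrm{const}+o(1)\,,\\
\frac{Y(u)+Y^\vee(w)}\ell&=k(u)-\frac{\omega(\ell)}\ell\,\log u+\mathrm{const}+o(1)\,.
\end{align*}
Now choose
$$
\Omega_*=\Big(\frac{\ell+2c}{2\sigma^2}-\frac{\omega(\ell)}\ell\Big)^{-1},\qquad\Psi_-=\Omega_*\Big(F+\frac Y\ell\Big)\,,\qquad\Psi_+=\log u+\Omega_*\Big(F^\vee-\frac{Y^\vee}\ell\Big)+\mathrm{const}\,.
$$
These functions satisfy the assumption of Lemma~\ref{lem:match}. In $\Psi_+-\Psi_-$ both $k(u)$ and $\log u$ cancel, so $m=o(\Gamma^{-1})$ for a suitable constant. Hence
$$
\Omega(\xi)=\frac{2\sigma^2}{\ell+2c}+\frac{4\sigma^4\,\omega(\ell)+o(1)}{\Gamma^3}\,.
$$
By Lemma~\ref{lem:complex}, the theorem holds with $\varpi(\log E)=\frac12\sigma^4\,\omega(2|\log E|-i\pi)$.
\end{proof}

\section{Application to the random field Ising chain}

\begin{proof}[Proof of Corollary~\ref{cor:DH}]
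The case $Z\equiv1$ is arithmetic and thus excluded. Take $L=1$, $M_n^2=1/(1+Z_n)$ and $t_n^2=Z_n/(1+Z_n)$. Then the Hypothesis holds, $(A,p,q)=(Z,1+Z,Z)$ and $\nu=2\alpha$. Let $\xi=(1-\epsilon^2)^{-1/2}-1$ and $X_{n+1}=\det(D_n^*D_n+\xi)/\prod_{k\leq n}M_k^2$. Expanding the tridiagonal determinant gives
$$
X_{n+1}=(1+\xi)(1+Z_n)X_n-Z_nX_{n-1}\,,\qquad X_1=1\,,\qquad X_2=1+\xi+\xi Z_1\,.
$$
The first component of a vector propagated by the matrices $(1+\xi)\left(\begin{smallmatrix}1&\epsilon\\ \epsilon Z_n&Z_n\end{smallmatrix}\right)$, $n\geq2$, obeys the same recursion. The above initial values come from the positive vector $\big(1,\xi Z_1/(\epsilon(1+\xi))\big)$. As the matrices are positive, $X_n$ grows at the rate of the top Lyapunov exponent. Hence
$$
\mathcal{L}(\epsilon)+\log(1+\xi)=\Omega(\xi)=\mathrm{const}+\int_0^\infty\frac\xi{\lambda+\xi}\,\rho(\lambda)\,\frac{d\lambda}\lambda\,.
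$$
Here $\rho$ is bounded and $\rho(\lambda)\sim2\overline Q\lambda^\alpha$ by Theorem~\ref{theo:gap}. With $j=\lceil\alpha\rceil-1$, insert
$$
\frac\xi{\lambda+\xi}=\sum_{k=1}^j(-1)^{k+1}\Big(\frac\xi\lambda\Big)^k+(-1)^j\Big(\frac\xi\lambda\Big)^j\frac\xi{\lambda+\xi}\,.
$$
The sum contributes a polynomial in $\xi$. For $\alpha\notin\mathbb{N}$, the substitution $\lambda=\xi y$ and dominated convergence show that the last term contributes $(-1)^j\big(2\pi\overline Q/|\sin\pi\alpha|+o(1)\big)\xi^\alpha$. For $\alpha\in\mathbb{N}$ it contributes $(-1)^j\big(2\overline Q+o(1)\big)\xi^\alpha\log(1/\xi)$. Finally, $\xi=\epsilon^2/2+\Oo(\epsilon^4)$ is analytic in $\epsilon^2$. The corollary follows with $C_Z=2^{1-\alpha}\pi\overline Q/|\sin\pi\alpha|$ in the first case and $C_Z=2^{2-\alpha}\overline Q$ in the second.
\end{proof}

\end{document}
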